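\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frz}{\mathfrak{z}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\pH}{{}^p\mathcal{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\rk}{rk}
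\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{satotate}{Sato--Tate Law}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{exampleintro}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Big Tannaka groups in every characteristic]{Complete intersections in abelian varieties have\\ big Tannaka groups in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14K12 (primary), 11G25, 11T23, 14F20, 18M25 (secondary).}
\keywords{Abelian varieties over finite fields, character sums, equidistribution, perverse sheaves, Tannaka categories, exterior algebras.}

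\begin{abstract}
We show that over a finite field of any characteristic, every smooth complete intersection of ample divisors in an abelian variety has a big convolution Tannaka group, provided that it has positive dimension and trivial stabilizer. Its character sums therefore follow the Sato--Tate law of a classical group. The same group occurs for any subvariety with trivial stabilizer whose Euler characteristic is large compared with its lower Betti numbers. The main point is that the indecomposable summands of the cohomology, viewed as a module over the cohomology ring of the abelian variety, are the irreducible constituents for a reductive subgroup of the Tannaka group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If one sums the characters of an abelian variety over a finite field along a subvariety, the results are distributed like the traces of random matrices in a compact group. This is a theorem of Forey, Fres\'an and Kowalski~\cite{FFK}, which extends work of Katz on the multiplicative group~\cite{KatzMellin}. It leaves the problem of computing the group, and to our knowledge this has been open even for smooth hypersurfaces. We solve the problem, up to scalars and connected components, for all smooth complete intersections with trivial stabilizer. There is no condition on the characteristic, the codimension or the degrees. The analogous results over the complex numbers rest on Gauss maps and Hodge theory. We use instead the cup product with classes from the abelian variety. It gives rise to a subgroup of the Tannaka group, and by the Lefschetz theorems this subgroup has so many invariants that only a classical group can contain it.

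\subsection{Tannaka groups of subvarieties}

Let $k$ be the algebraic closure of a finite field of characteristic $p$, and let $F=\overline{\bbQ}_\ell$ for a prime $\ell\neq p$. Let $A$ be an abelian variety of dimension $g$ over $k$ and $X\subset A$ an integral subvariety of dimension $d>0$, with perverse intersection complex $\delta_X$. We call $X$ \emph{nondivisible} if $X+a\neq X$ for all nonzero $a\in A(k)$, and \emph{symmetric up to translation} if $X=a-X$ for some $a\in A(k)$. Suppose that $X$ is nondivisible. By~\cite{KWVanishing, WeissauerVanishing} the convolution powers of $\delta_X$ are governed by a reductive group
\[
 G_X\;\subset\;\GL(V), \qquad \text{where}\quad \dim_F V \;=\; N \;:=\; \chi(A,\delta_X).
\]
We denote by $G_X^\ast$ the derived group of its identity component. We say that $G_X$ is \emph{big} if $G_X^\ast$ is $\SL(V)$, or the special orthogonal or symplectic group of a nondegenerate bilinear form on $V$.

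In characteristic zero much is known. Kr\"amer and Weissauer proved bigness for a general theta divisor~\cite{KWGeneric}. Lawrence and Sawin proved it for smooth hypersurfaces, apart from some numerical cases with $g\le 3$~\cite{LS}. Smooth subvarieties with ample normal bundle and $d<(g-1)/2$ are treated by Javanpeykar, Kr\"amer, Lehn and Maculan in~\cite{JKLM}, and the exceptional groups left open there are dealt with in~\cite{KLM}. The last three papers build on the relation between weights and fibers of the Gauss map from~\cite{KraemerMicrolocal}. In characteristic $p$ the Gauss map need not be separable, and spreading out from characteristic zero only reaches primes that are large in terms of the numerical invariants of $X$. The groups have been computed in special cases, such as curves in their Jacobians and Fano surfaces of cubic threefolds, see~\cite{FFK}.

\subsection{Complete intersections}

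By a \emph{smooth complete intersection} we mean a scheme-theoretic intersection $X=D_1\cap\dots\cap D_c$ of $c\ge 1$ ample divisors on $A$ that is smooth of dimension $d=g-c>0$. The divisors may be singular, and their classes need not be proportional. Our main result is the following (see theorem~\ref{thm:ci}):

\begin{theoremintro}\label{thmA}
Let $X\subset A$ be a nondivisible smooth complete intersection. Then
\[
 G_X^\ast \;=\;
 \begin{cases}
 \SL_N & \text{if $X$ is not symmetric up to translation},\\
 \SO_N & \text{if $X$ is symmetric up to translation and $d$ is even},\\
 \Sp_N & \text{if $X$ is symmetric up to translation and $d$ is odd}.
 \end{cases}
\]
\end{theoremintro}

For hypersurfaces nondivisibility is only a normalization, since every smooth ample divisor is the preimage of a nondivisible one under an \'etale isogeny.

Suppose now that $A$ and $X$ are defined over $\bbF_q$. For a character $\psi\colon A(\bbF_{q^n})\to\bbC^\times$ put
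\[
 S(\psi)\;:=\;q^{-nd/2}\sum_{x\in X(\bbF_{q^n})}\psi(x).
\]
Theorem~\ref{thmA} gives the distribution of the size of these sums (see section~\ref{sec:equidistribution}):

\begin{satotate}
Let $X\subset A$ be as in theorem~\ref{thmA}. Then for every bounded continuous function $f\colon\bbR\to\bbR$ we have
\[
 \lim_{m\to\infty}\;\frac1m\sum_{n=1}^m\;\frac{1}{|A(\bbF_{q^n})|}\sum_{\psi}f(|S(\psi)|)\;=\;\int_\Gamma f(|\tr\gamma|)\,d\gamma .
\]
Here $d\gamma$ is the Haar probability measure on a compact group $\Gamma$, which is $\SU(N)$ in the first case of the theorem, $\SO(N)$ or $\mathrm{O}(N)$ in the second, and $\USp(N)$ in the third.
\end{satotate}

We do not decide between $\SO(N)$ and $\mathrm{O}(N)$. For odd $N$ they give the same law.

\subsection{Two cohomological criteria}

Theorem~\ref{thmA} comes from a criterion that only involves cohomology and allows arbitrary singularities. The group $H:=\rH^1(A,F)$ acts by cup product on the intersection cohomology $\IH^i(X)=\rH^{i-d}(A,\delta_X)$. Put
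\begin{equation}\label{eq:v}
 v(X)\;:=\;\rk\Bigl(\{\alpha\in\IH^d(X)\mid H\cdot\alpha=0\}\;\longrightarrow\;\IH^d(X)/H\cdot\IH^{d-1}(X)\Bigr).
\end{equation}
For a smooth complete intersection this is the dimension of the vanishing cohomology. Two vanishing classes turn out to be enough (see theorem~\ref{thm:criteria}):

\begin{theoremintro}\label{thmB}
Let $X\subset A$ be a nondivisible integral subvariety of dimension $d>0$ such that the restriction map $\rH^i(A,F)\to\IH^i(X)$ is surjective for all $i<d$. If $v(X)\ge2$, then $G_X$ is big.
\end{theoremintro}

The surjectivity holds for instance for every smooth surface that is embedded in its Albanese variety. The bound on $v(X)$ is sharp:

\begin{exampleintro}
Let $C$ be a nonhyperelliptic curve of genus $g\ge4$ in its Jacobian. The surface $X=C+C$ is the symmetric square of $C$. It has $\rH^1(X,F)=H$ and $v(X)=1$. Since $\delta_X$ is a direct summand of $\delta_C*\delta_C$, the group $G_X$ is a quotient of $G_C\subset\GL_{2g-2}$. As $N=\binom{2g-2}{2}$, its dimension is too small for it to be big.
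\end{exampleintro}

Without any Lefschetz property we still get bigness from the Betti numbers alone (see again theorem~\ref{thm:criteria}):

\begin{theoremintro}\label{thmC}
Let $X\subset A$ be a nondivisible integral subvariety of dimension $d>0$, and let $b=\sum_{i<d}\dim\IH^i(X)$. If
\[
 \chi(A,\delta_X)\;>\;192\,g^2b^2,
\]
then $G_X$ is big.
\end{theoremintro}

For example, fix any smooth integral subvariety $Y\subset A$ of dimension at least two and an ample line bundle $L$ on $Y$. For smooth $X\in|L^{\otimes m}|$ the number $b$ does not depend on $m$, while $\chi(A,\delta_X)$ grows like $m^{\dim Y}$. So once $m$ is large, \emph{every} smooth nondivisible member of this linear system has a big Tannaka group.

\subsection{The cup product subgroup}

Both criteria rest on a general fact about perverse sheaves. The ring $\Lambda=\rH^\bullet(A,F)$ is the exterior algebra on $H$, and the cohomology of any perverse sheaf on $A$ is a graded module over it. We show that the Krull--Schmidt decomposition of this module is a branching rule (see theorem~\ref{thm:subgroup}):

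\begin{theoremintro}\label{thmD}
Let $P$ be a simple perverse sheaf on $A$ with $\chi(A,P)\neq0$ and Tannaka group $G_P\subset\GL(V)$. Write
\[
 \rH^\bullet(A,P)\;\simeq\;M_1^{\oplus m_1}\oplus\dots\oplus M_s^{\oplus m_s}
\]
with pairwise nonisomorphic indecomposable graded $\Lambda$-modules $M_i$. Then there is a reductive subgroup $K\subset G_P$ with
\[
 V_{\vert K}\;\simeq\;W_1^{\oplus m_1}\oplus\dots\oplus W_s^{\oplus m_s}
\]
for pairwise nonisomorphic irreducible representations $W_i$. The dimension of $W_i$ is the Euler characteristic of $M_i$, and $W_i$ is trivial if and only if $M_i$ is the module $F$ in degree zero.
\end{theoremintro}

That a structure on cohomology which is compatible with the K\"unneth isomorphism constrains the Tannaka group is used in~\cite{KLM}, where the Hodge decomposition yields a cocharacter. The $\Lambda$-module structure goes back to the derivative complex of Green and Lazarsfeld~\cite{GL}, see also~\cite{LP}. We turn it into a reductive group by the semisimplification of Andr\'e and Kahn~\cite{AK}, which in~\cite{KWVanishing} is applied to the sheaves themselves. The group $K$ then plays the role of a local monodromy group in the work of Katz~\cite{KatzESDE}. Under the hypotheses of theorem~\ref{thmB} it allows us to construct a cocharacter with weights $(1,0,\dots,0,-1)$, and a theorem of Kostant finishes the proof.

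\subsection*{Conventions}
Subvarieties are closed, and reductive groups may be disconnected. Perverse sheaves are assumed to come from pure perverse sheaves over a finite subfield of $k$. Hence they are semisimple, and the decomposition theorem and hard Lefschetz theorem apply to them~\cite[sect.~5.4]{BBDG}. We omit Tate twists.

\section{Cup products and Tannaka groups}

In this section we recall the Tannaka formalism in positive characteristic and construct the subgroup of theorem~\ref{thmD}.

\subsection{Tannaka categories}

Let $\rD(A)\subset\rD^b_c(A,F)$ be the full subcategory of finite direct sums of shifted perverse sheaves. The group law $\sigma\colon A\times A\to A$ defines the convolution product
\[
 P*Q\;:=\;R\sigma_*(P\boxtimes Q).
\]
It makes $\rD(A)$ a rigid symmetric monoidal category. The unit is the skyscraper sheaf $\delta_0$, and the dual $P^\vee$ is the pullback of the Verdier dual under $x\mapsto-x$. An object of $\rD(A)$ is called \emph{negligible} if all its simple constituents have Euler characteristic zero. We will use the following results of Kr\"amer and Weissauer. For the first three see~\cite{KWVanishing} and~\cite{WeissauerVanishing}, and for the last one~\cite[th.~2 and sect.~10]{WeissauerConnected}.

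\begin{theorem}\label{thm:recall}
With the above notation:
\begin{enumerate}
\item Every perverse sheaf on $A$ has nonnegative Euler characteristic. A simple one is negligible if and only if it has the form $L\otimes\pi^*Q[\dim B]$, where $L$ is a local system of rank one, $\pi\colon A\to A/B$ is the quotient by a nonzero abelian subvariety, and $Q$ is perverse.
\item The convolution of a negligible object with any object is negligible. The convolution of two perverse sheaves is the direct sum of a perverse sheaf and a negligible object.
\item Let $P$ be a simple perverse sheaf that is not negligible. Take the full subcategory of direct summands of finite direct sums of objects $P^{*a}*(P^\vee)^{*b}$, and divide it by the morphisms that factor through negligible objects. The resulting tensor category $\langle P\rangle$ is equivalent to $\Rep(G_P)$ for a reductive group $G_P$, and $P$ corresponds to a faithful irreducible representation $V$ of dimension $\chi(A,P)$.
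\item The one-dimensional representations of $G_P$ and the irreducible representations of $G_P/G_P^\circ$ correspond to skyscraper sheaves $\delta_a$ with $a\in A(k)$.
\end{enumerate}
\end{theorem}

If $X\subset A$ is nondivisible, then $\delta_X$ is not negligible by (1), and we put $G_X:=G_{\delta_X}$. The next lemma is well known in characteristic zero~\cite[sect.~1.2 and prop.~3.3]{JKLM}, \cite[lemma~2.1]{KWGeneric}. The proof is the same here.

\begin{lemma}\label{lem:irreducible}
Let $X\subset A$ be a nondivisible integral subvariety of dimension $d$. Then $G_X^\ast$ acts irreducibly on $V$. It preserves a nonzero bilinear form if and only if $X$ is symmetric up to translation, and this form is then symmetric for even $d$ and alternating for odd $d$.
\end{lemma}

\begin{proof}
By theorem~\ref{thm:recall}(4), the subrepresentation $\End_{G_X^\circ}(V)\subset V\otimes V^\vee$ corresponds to a sum of skyscraper sheaves $\delta_a$. Each of them satisfies $\delta_a*\delta_X\simeq\delta_X$, so $a=0$. Hence $\End_{G_X^\circ}(V)=\End_{G_X}(V)=F$, and $G_X^\circ$ acts irreducibly. Its center acts by scalars, so $G_X^\ast$ acts irreducibly as well.

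It follows that the $G_X^\ast$-invariants in $V\otimes V$ have dimension at most one. They are nonzero if and only if $V\otimes V$ contains a one-dimensional representation of $G_X$. This means that $\delta_X\simeq\delta_a*\delta_X^\vee=\delta_{a-X}$ for some $a\in A(k)$. In this case the fiber of the sum map $X\times X\to A$ over $a$ is a copy of $X$, and the stalk $\mathcal{H}^0(\delta_X*\delta_X)_a$ is spanned by the class of a smooth point of this fiber. Exchanging the two factors preserves the class of a point, and the shifts in $F[d]\boxtimes F[d]$ contribute the sign $(-1)^d$.
\end{proof}

\subsection{Modules over the exterior algebra}

Let $\Mod(\Lambda)$ be the category of finite-dimensional $\bbZ$-graded $\Lambda$-modules with morphisms of degree zero. Every $x\in H$ satisfies $\sigma^*x=x\otimes1+1\otimes x$. With this comultiplication and the Koszul sign rule, $\Mod(\Lambda)$ is a rigid symmetric monoidal category. Its unit $\mathbf 1$ is the module $F$ in degree zero, and the categorical dimension of a module $M$ is
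\[
 \chi(M)\;:=\;\sum_{j}(-1)^j\dim M^j.
\]
By the K\"unneth formula we have a symmetric monoidal functor
\[
 \bbH\colon\quad\rD(A)\;\longrightarrow\;\Mod(\Lambda),\qquad P\;\longmapsto\;\rH^\bullet(A,P).
\]
For $x\in H$ let $M_x$ be the cohomology of the complex
\[
 \cdots\;\longrightarrow\;M^{j-1}\;\stackrel{x}{\longrightarrow}\;M^j\;\stackrel{x}{\longrightarrow}\;M^{j+1}\;\longrightarrow\;\cdots
\]
This is a graded vector space of Euler characteristic $\chi(M)$, and $(M\otimes M')_x\simeq M_x\otimes M'_x$. The functor $M\mapsto M_x$ is that of Duflo and Serganova~\cite{DS}.

We call $x\in H$ \emph{general} if it restricts to a nonzero class on every nonzero abelian subvariety of $A$. There are only countably many abelian subvarieties and $F$ is uncountable, so the general classes are Zariski dense in $H$.

\begin{lemma}\label{lem:general}
Let $x\in H$ be general and $P\in\rD(A)$.
\begin{enumerate}
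\item If $P$ is negligible, then $\bbH(P)_x=0$.
\item If $P$ is perverse, then $\bbH(P)_x$ is concentrated in degree zero, where it has dimension $\chi(A,P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $P=L\otimes\pi^*Q[\dim B]$ as in theorem~\ref{thm:recall}(1). Let $\mu\colon B\times A\to A$ be the sum map. Then $\mu^*P\simeq L_{\vert B}\boxtimes P$. Letting $\Lambda$ act through $\mu^*$, we get an isomorphism of modules
\[
 \rH^\bullet(B\times A,\mu^*P)\;\simeq\;\rH^\bullet(B,L)\otimes\bbH(P).
\]
Since $\mu$ is a trivial fibration, the left hand side has $\bbH(P)$ as a direct summand. On the right hand side $\rH^\bullet(B,L)$ is either zero or the exterior algebra on $\rH^1(B,F)$. As $x_{\vert B}\neq0$, we have $\rH^\bullet(B,L)_x=0$ in both cases. The claim follows.

(2) For $n\ge1$ write $P^{*n}$ as the sum of a perverse sheaf $P_n$ and a negligible object. By (1) we have
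\[
 (\bbH(P)_x)^{\otimes n}\;\simeq\;\bbH(P_n)_x.
\]
The cohomology of a perverse sheaf on $A$ lies in degrees $-g,\dots,g$. Since $n$ is arbitrary, $\bbH(P)_x$ must be concentrated in degree zero.
\end{proof}

\subsection{Direct summands}

Semisimplification kills the indecomposable modules of Euler characteristic zero. We now check that they do not occur in the cases of interest. The final step of the proof is a depth argument of the kind used for cohomology support loci in~\cite{Schnell, WeissauerVanishing}.

\begin{proposition}\label{prop:summands}
Let $P$ be a simple perverse sheaf that is not negligible. Then every nonzero direct summand $M$ of $\bbH(P)$ in $\Mod(\Lambda)$ has $\chi(M)>0$.
\end{proposition}

\begin{proof}
By lemma~\ref{lem:general} we have $\chi(M)=\dim M_x$ for general $x$. Suppose that this number is zero. Then
\[
 \Sigma\;:=\;\{x\in H\mid M_x\neq0\}
\]
is a proper Zariski closed subset of $H$. It contains the origin because $M\neq0$.

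For an abelian subvariety $B\subset A$ with quotient map $\pi\colon A\to A/B$, let
\[
 H_B\;:=\;\ker\bigl(H\to\rH^1(B,F)\bigr)\;=\;\pi^*\rH^1(A/B,F),
\]
and let $H_B^\circ\subset H_B$ be the dense subset of classes that are general on $A/B$. Every $x\in H$ lies in some $H_B^\circ$: Take for $B$ the largest abelian subvariety on which $x$ vanishes. For $x\in H_B^\circ$, the decomposition theorem and lemma~\ref{lem:general} on $A/B$ give
\begin{equation}\label{eq:stratum}
 \dim\bbH(P)_x^j\;=\;\chi\bigl(A/B,\,\pH^j(R\pi_*P)\bigr)\qquad\text{for all } j\in\bbZ.
\end{equation}
Write $\bbH(P)=M\oplus M'$. The functions $x\mapsto\dim M_x^j$ and $x\mapsto\dim(M')_x^j$ are upper semicontinuous on $H_B$, and by~\eqref{eq:stratum} their sum is constant on $H_B^\circ$. So both take their generic value at every point of $H_B^\circ$. In particular, if $\Sigma$ meets $H_B^\circ$, then it contains $H_B$. Thus $\Sigma$ is a countable union of subspaces $H_B$. Since $F$ is uncountable, each irreducible component of $\Sigma$ is such a subspace.

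Fix a component $H_B$ of $\Sigma$. It has codimension $2e$ in $H$, where $e=\dim B>0$. The perverse sheaf $P$ is simple and is not a pullback from $A/B$, since otherwise it would be negligible. By~\cite[4.2.4 and 4.2.6]{BBDG} it follows that $\pH^j(R\pi_*P)=0$ for $|j|\ge e$. Hence
\begin{equation}\label{eq:amplitude}
 M_x^j\;=\;0\qquad\text{for } x\in H_B^\circ \text{ and } |j|\ge e.
\end{equation}

Let $R$ be the local ring of the affine space $H$ at the generic point of $H_B$. It is regular of dimension $2e$. Multiplication by the universal element of $H$ makes $M\otimes_FR$ a bounded complex of finite free $R$-modules. Its cohomology is nonzero and of finite length, because $H_B$ is a component of $\Sigma$. The minimal free complex homotopic to it has in degree $j$ a term whose rank is the generic value of $\dim M_x^j$ on $H_B$. By~\eqref{eq:amplitude} this complex has length at most $2e-2$. The acyclicity lemma~\cite[lemme~I.1.8]{PS} then shows that it is a free resolution of a nonzero module of finite length. But such a module has projective dimension $2e$, a contradiction.
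\end{proof}

\subsection{Semisimplification}

Let $\cS$ be the quotient of $\Mod(\Lambda)$ by the tensor ideal of all morphisms $f\colon M\to M'$ such that $f'\circ f$ has categorical trace zero for every $f'\colon M'\to M$. Nilpotent endomorphisms in $\Mod(\Lambda)$ have trace zero. So by~\cite{AK}, see also~\cite[th.~2.6]{EO}, the category $\cS$ is a semisimple abelian rigid symmetric tensor category with the following properties:
\begin{itemize}
\item An indecomposable module $M$ becomes zero in $\cS$ if $\chi(M)=0$, and it becomes simple if $\chi(M)\neq0$.
\item Two indecomposable modules with nonzero Euler characteristic are isomorphic in $\cS$ only if they are isomorphic in $\Mod(\Lambda)$.
\end{itemize}

\begin{theorem}\label{thm:subgroup}
Let $P$ be a simple perverse sheaf that is not negligible, and write $\bbH(P)\simeq\bigoplus_iM_i^{\oplus m_i}$ with pairwise nonisomorphic indecomposable modules $M_i$. Then there is a reductive subgroup $K\subset G_P$ such that
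\[
 V_{\vert K}\;\simeq\;\bigoplus_iW_i^{\oplus m_i},
\]
where the $W_i$ are pairwise nonisomorphic irreducible representations of dimension $\chi(M_i)$. Moreover $W_i$ is trivial if and only if $M_i\simeq\mathbf 1$.
\end{theorem}

\begin{proof}
If $Q\in\rD(A)$ is negligible, then by lemma~\ref{lem:general}(1) all direct summands of $\bbH(Q)$ have Euler characteristic zero. So $\bbH(Q)$ vanishes in $\cS$. Hence $\bbH$ induces an $F$-linear symmetric tensor functor
\[
 \Phi\colon\quad\Rep(G_P)\;\simeq\;\langle P\rangle\;\longrightarrow\;\cS.
\]
Let $\cS_P\subset\cS$ be the full subcategory of direct summands of objects in its image. This is a semisimple rigid tensor category generated by $\Phi(V)$. By proposition~\ref{prop:summands}, applied to the simple objects of $\langle P\rangle$, the dimension of every object of $\cS_P$ is a nonnegative integer. So $\cS_P$ is Tannakian by Deligne's criterion~\cite[th.~7.1]{Deligne}. It is neutral because it is finitely generated and $F$ is algebraically closed~\cite[cor.~6.20]{Deligne}. Thus $\cS_P\simeq\Rep(K)$ for a reductive group $K$.

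Any two fiber functors on $\Rep(G_P)$ over $F$ are isomorphic, so $\Phi$ is isomorphic to the restriction along a homomorphism $K\to G_P$. This homomorphism is a closed embedding by~\cite[prop.~2.21(b)]{DM}. Let $W_i$ be the representation that corresponds to $M_i$. We have $\chi(M_i)\neq0$ by proposition~\ref{prop:summands}, so the assertions follow from the two properties of $\cS$ listed above.
\end{proof}

\section{Subgroups with many invariants}

This section is pure representation theory. Let $V$ be an $F$-vector space of dimension $N$ and $\frg\subset\mathfrak{sl}(V)$ a semisimple Lie algebra that acts irreducibly. We call $\frg$ \emph{big} if it is $\mathfrak{sl}(V)$, or $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$ for a nondegenerate bilinear form. Let $K\subset\GL(V)$ be a reductive subgroup that normalizes $\frg$. We give two conditions on $K$ which force $\frg$ to be big.

\subsection{One nontrivial constituent}

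We will use the following result of Kostant, see~\cite[th.~1.2]{KatzESDE}:

\begin{theorem}\label{thm:kostant}
If $\frg$ contains an element whose matrix in some basis of $V$ is $\diag(1,0,\dots,0,-1)$, then $\frg$ is big.
\end{theorem}

\begin{proposition}\label{prop:one-constituent}
Suppose that $V=W\oplus U$, where $W$ is a nontrivial irreducible representation of $K$ and $K$ acts trivially on $U$. If $\dim U\ge2$, then $\frg$ is big.
\end{proposition}

\begin{proof}
We write endomorphisms of $V$ as block matrices. By Schur's lemma, every element of the Lie algebra $\frz:=\frg^K$ has the form
\[
 (c,D)\;:=\;c\cdot\mathrm{id}_W\oplus D\qquad\text{with } c\in F \text{ and } D\in\End(U).
\]
The $K$-equivariant projection $\frg\to\frz$ does not change the block in $\End(U)$. Hence:
\begin{equation}\label{eq:block}
 \text{\emph{If an element of $\frg$ has the block $D\in\End(U)$, then $(c,D)\in\frz$ for some $c$.}}
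\end{equation}

We first describe the off-diagonal blocks. Let $E=\Hom_K(W,\frg)$ and $E'=\Hom_K(W^\vee,\frg)$. Since $W$ is nontrivial, the values of any $\xi\in E$ and $\eta\in E'$ have zero block in $\End(U)$. By Schur's lemma there are $\beta_\xi\in U^\vee$ and $y_\eta\in U$ with
\[
 \xi(w)\,z\;=\;\beta_\xi(z)\,w
 \qquad\text{and}\qquad
 \mathrm{pr}_U\bigl(\eta(\varphi)\,w\bigr)\;=\;\varphi(w)\,y_\eta
\]
for all $w\in W$, $\varphi\in W^\vee$ and $z\in U$. We claim that the linear maps
\begin{equation}\label{eq:surjective}
 E\longrightarrow U^\vee,\quad\xi\longmapsto\beta_\xi
 \qquad\text{and}\qquad
 E'\longrightarrow U,\quad\eta\longmapsto y_\eta
\end{equation}
are surjective. Indeed, the block in $\Hom(U,W)$ of an element of $\frg$ only depends on its $W$-isotypic component. So the common kernel of the $\beta_\xi$ is
\[
 U_0\;=\;\{z\in U\mid\frg z\subset U\}.
\]
This subspace is stable under $\frz$, because $\frz$ preserves $U$. By~\eqref{eq:block} we have $\frg z=\frz z$ for $z\in U_0$. So $U_0$ is stable under $\frg$, and therefore zero. This proves the claim for the first map, and the same argument for $V^\vee$ proves it for the second. We now distinguish two cases.

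\medskip

\emph{Case 1: There is $\xi\in E$ with $\beta_\xi\neq0$ whose values have zero block in $\Hom(W,U)$.} This always holds if $W\not\simeq W^\vee$. Put $\beta=\beta_\xi$ and choose $w,\varphi$ with $\varphi(w)=1$. For $\eta\in E'$, the block in $\End(U)$ of the commutator $[\eta(\varphi),\xi(w)]$ is $y_\eta\otimes\beta$. By~\eqref{eq:block} and~\eqref{eq:surjective} we thus find for every $y\in U$ an element $(c_y,y\otimes\beta)\in\frz$. Since $\dim U\ge2$, there are nonzero $y_1,y_2\in U$ with $\beta(y_1)=1$ and $\beta(y_2)=0$. Then
\[
 \bigl[(c_{y_2},y_2\otimes\beta),\,(c_{y_1},y_1\otimes\beta)\bigr]\;=\;(0,y_2\otimes\beta)
\]
is a nilpotent element of $\frg$ of rank one. Complete it to an $\mathfrak{sl}_2$-triple in $\frg$. The semisimple element of this triple is $\diag(1,0,\dots,0,-1)$ in a suitable basis, so theorem~\ref{thm:kostant} applies.

\medskip

\emph{Case 2: There is no such $\xi$.} Then $W$ carries a nondegenerate $K$-invariant form with $\langle w',w\rangle=\varepsilon\langle w,w'\rangle$ for a sign $\varepsilon$. We identify $E'$ with $E$ via $w\mapsto\langle w,-\rangle$. By assumption $y_\xi=0$ implies $\beta_\xi=0$. As both maps in~\eqref{eq:surjective} are surjective, there is a nondegenerate bilinear form $\theta$ on $U$ with
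\[
 \beta_\xi\;=\;\theta(y_\xi,-)\qquad\text{for all }\xi\in E.
\]
Let $Z=(c,D)\in\frz$. For $\xi\in E$ the map $\xi'\colon w\mapsto[Z,\xi(w)]$ again lies in $E$, and
\[
 y_{\xi'}\;=\;(D-c)\,y_\xi,\qquad\beta_{\xi'}\;=\;-\beta_\xi\circ(D-c).
\]
It follows that $\theta((D-c)y,z)+\theta(y,(D-c)z)=0$ for all $y,z\in U$. Hence $\tr D=c\dim U$, and $0=\tr Z=cN$. So every element of $\frz$ vanishes on $W$.

Now choose $w,w'\in W$ with $\langle w,w'\rangle=1$. Given $y,y'\in U$, pick $\xi,\eta\in E$ with $y_\xi=y$ and $y_\eta=y'$. The block in $\End(U)$ of $[\xi(w),\eta(w')]$ is
\[
 D_{y,y'}\colon\quad z\;\longmapsto\;\theta(y',z)\,y-\varepsilon\,\theta(y,z)\,y'.
\]
By~\eqref{eq:block} we get $(0,D_{y,y'})\in\frg$. The trace of this element vanishes, which says that $\theta(y',y)=\varepsilon\,\theta(y,y')$. So $\theta$ is symmetric or alternating. Since $\dim U\ge2$, we can take for $y,y'$ a basis of a nondegenerate plane in $U$. Then $D_{y,y'}$ kills the orthogonal complement of this plane and induces an automorphism of trace zero on the plane. Hence a multiple of $(0,D_{y,y'})$ is $\diag(1,0,\dots,0,-1)$ in a suitable basis, and theorem~\ref{thm:kostant} applies again.
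\end{proof}

\subsection{A rank estimate}

If there are several nontrivial constituents, we need more invariants. The following is a variant of the known principle that an irreducible Lie algebra with an element of small rank is big, see~\cite{Zarhin}.

\begin{proposition}\label{prop:rank}
Suppose that some irreducible representation of $K$ occurs in $V$ with multiplicity one, and let $r=N-\dim V^K$. If $N>12r^2$, then $\frg$ is big.
\end{proposition}

\begin{proof}
We may assume $N>1$. Let $\frg_1,\dots,\frg_s$ be the simple factors of $\frg$. Then $V=V_1\otimes\dots\otimes V_s$ with nontrivial irreducible representations $V_i$ of $\frg_i$. Let $e_i\in\frg_i$ be a root vector for the highest root $\alpha_i$. We claim that its rank on $V$ satisfies
\begin{equation}\label{eq:rank}
 \rk e_i\;\le\;2r.
\end{equation}

The group $K$ does not centralize $\frg_i$. Otherwise $\frg_i$ would preserve the constituent of multiplicity one and act on it by scalars, hence trivially, whereas $V$ is a sum of copies of $V_i$ as a representation of $\frg_i$. So there are $\gamma\in K$ and $Y\in\frg_i$ such that
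\[
 Y'\;:=\;\gamma Y\gamma^{-1}-Y\;=\;(\gamma-1)Y\gamma^{-1}+Y(\gamma^{-1}-1)
\]
is nonzero. The second expression shows that $\rk Y'\le2r$. Since $\gamma$ permutes the simple factors, $Y'$ has a nonzero component in $\frg_i$. The adjoint orbit of this component spans $\frg_i$. So after conjugation we may assume that $e_i$ has a nonzero coefficient in the root space decomposition of $Y'$. The root $\alpha_i$ is the only root of $\frg$ whose pairing with the coroot $\alpha_i^\vee$ is at least two. Therefore $\tau^2\Ad(\alpha_i^\vee(\tau^{-1}))\,Y'$ specializes to a nonzero multiple of $e_i$ at $\tau=0$. This proves~\eqref{eq:rank}.

We have $\rk e_i\ge N/\dim V_i$. So if $s\ge2$, then
\[
 N\;\le\;\frac{N}{\dim V_1}\cdot\frac{N}{\dim V_2}\;\le\;4r^2,
\]
contrary to our assumption. Hence $\frg$ is simple. By~\cite[th.~8.2]{CSUW} it is generated by $t$ long root elements, that is, conjugates of $e_1$, where $t$ is given in the table below. The last column is a lower bound for the dimension of a nontrivial irreducible representation whose image is not big.
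\[
\begin{array}{l|c|c}
 \text{type} & t & \text{lower bound}\\ \hline
 A_n & n+1 & \max\{4,\;n(n+1)/2\}\\
 B_n,\ n\ge3 & n+1 & \min\{2^n,\;n(2n+1)\}\\
 C_n,\ n\ge2 & 2n & \max\{10,\;2n^2-n-1\}\\
 D_n,\ n\ge4 & n & \min\{2^{n-1},\;n(2n-1)\}\\
 G_2 & 4 & 7\\
 F_4,E_6,E_7,E_8 & 5 & 26
\end{array}
\]
The sum of the images of the $t$ generators is a nonzero subrepresentation of $V$, so $N\le2rt$ by~\eqref{eq:rank}. If $\frg$ is not big, the table shows $t^2\le3N$. Then $N^2\le4r^2t^2\le12r^2N$, again a contradiction.
\end{proof}

\section{Subvarieties with big Tannaka group}

We now apply the two previous sections to intersection complexes. Throughout, $X\subset A$ is a nondivisible integral subvariety of dimension $d>0$. We put $b_i=\dim\IH^i(X)$, $N=\chi(A,\delta_X)$ and $v=v(X)$.

\subsection{The two criteria}

By Poincar\'e duality we have $b_i=b_{2d-i}$, so
\begin{equation}\label{eq:N-v}
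 N-v\;=\;(b_d-v)+2\sum_{i<d}(-1)^{d-i}\,b_i.
\end{equation}

\begin{theorem}\label{thm:criteria}
The group $G_X$ is big in each of the following cases:
\begin{enumerate}
\item The map $\rH^i(A,F)\to\IH^i(X)$ is surjective for all $i<d$, and $v\ge2$.
\item We have $N>192\,g^2b^2$, where $b=b_0+\dots+b_{d-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The semisimple Lie algebra $\frg=\Lie G_X^\ast$ acts irreducibly on $V$ by lemma~\ref{lem:irreducible}. It is normalized by the subgroup $K\subset G_X$ of theorem~\ref{thm:subgroup}. Decompose the module
\[
 \bbH(\delta_X)\;=\;\IH^{d+\bullet}(X)
\]
into indecomposable summands. The multiplicity of $\mathbf 1$ is the rank of the composition pairing between $\Hom(\mathbf 1,\bbH(\delta_X))$ and $\Hom(\bbH(\delta_X),\mathbf 1)$. By~\eqref{eq:v} this rank is $v$, so
\[
 \dim V^K\;=\;v.
\]
Since $\IH^0(X)$ has dimension one, exactly one summand $M$ is nonzero in degree $-d$. It has multiplicity one and is not isomorphic to $\mathbf 1$. So it corresponds to a nontrivial irreducible representation $W$ of $K$ that occurs in $V$ with multiplicity one.

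(1) The submodule $M$ contains $\IH^0(X)$, hence the image of $\Lambda$, hence $\IH^i(X)$ for all $i<d$. The class of an ample divisor on $A$ lies in $\Lambda$. So by the hard Lefschetz theorem $M$ also contains $\IH^i(X)$ for all $i>d$. The other summands are then concentrated in degree zero, so they are isomorphic to $\mathbf 1$. Thus $V=W\oplus V^K$, and proposition~\ref{prop:one-constituent} applies.

(2) The annihilator of $H$ in $\IH^d(X)$ has codimension at most $2g\,b_{d+1}=2g\,b_{d-1}$, and $H\cdot\IH^{d-1}(X)$ has dimension at most $2g\,b_{d-1}$. Hence $b_d-v\le4g\,b_{d-1}$. By~\eqref{eq:N-v} we get
\[
 0\;\le\;N-\dim V^K\;\le\;4g\,b_{d-1}+2\sum_{i\le d-2}b_i\;\le\;4gb,
\]
so proposition~\ref{prop:rank} applies.
\end{proof}

\subsection{Complete intersections}

It remains to count the vanishing classes on a complete intersection. Let $C_g=\frac1g\binom{2g}{g-1}$ be the $g$-th Catalan number.

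\begin{lemma}\label{lem:ci}
Let $X=D_1\cap\dots\cap D_c$ be a smooth complete intersection. Then the map $\rH^i(A,F)\to\rH^i(X,F)$ is bijective for $i<d$, and
\[
 v\;=\;N-\frac{g-d}{g}\binom{2g}{d}\;\ge\;\binom{g-1}{d}\,(g!-C_g).
\]
\end{lemma}

\begin{proof}
The smooth variety $A\smallsetminus X$ is covered by $c$ affine open subsets. By Artin vanishing its cohomology is zero in degrees $\ge g+c$, so its cohomology with compact support is zero in degrees $\le d$. Hence the restriction map is bijective for $i<d$ and injective for $i=d$. In particular $X$ is connected.

Let $I\subset\rH^d(X,F)$ be the image of $\rH^d(A,F)$. Then $H\cdot\rH^{d-1}(X,F)=I$, and by Poincar\'e duality the annihilator of $H$ in $\rH^d(X,F)$ is $I^\perp$. The intersection form on $I$ is
\[
 (\alpha,\beta)\;\longmapsto\;\int_AD_1\cdots D_c\cdot\alpha\cdot\beta.
\]
To see that it is nondegenerate, cut out a smooth subvariety $Y\subset A$ of dimension $d+1$ by general members of very ample multiples of $D_1,\dots,D_{c-1}$. Then $\rH^d(A,F)=\rH^d(Y,F)$, and nondegeneracy is the hard Lefschetz theorem for the class of $D_c$ on $Y$. It follows that
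\[
 v\;=\;\dim I^\perp\;=\;b_d-\binom{2g}{d}.
\]
Now~\eqref{eq:N-v} gives
\[
 N-v\;=\;\binom{2g}{d}-2\binom{2g-1}{d-1}\;=\;\frac{g-d}{g}\binom{2g}{d}\;=\;\binom{g-1}{d}\prod_{i=0}^{d-1}\frac{2g-i}{g-i}.
\]
The last product increases with $d$ and equals $C_g$ for $d=g-1$.

On the other hand the total Chern class of $X$ is $\prod_i(1+D_i)^{-1}$, so
\[
 N\;=\;(-1)^dc_d(X)\;=\sum_{a_1+\dots+a_c=d}D_1^{a_1+1}\cdots D_c^{a_c+1}.
\]
This sum has $\binom{g-1}{d}$ terms. By Riemann--Roch we have $D_i^g\ge g!$. The Khovanskii--Teissier inequality $(L_1\cdots L_g)^g\ge\prod_iL_i^g$ for ample classes $L_i$, which is valid in any characteristic~\cite[sect.~1.6.A]{Lazarsfeld}, then shows that each term is at least $g!$. The claim follows.
\end{proof}

\begin{theorem}\label{thm:ci}
If $X\subset A$ is a nondivisible smooth complete intersection, then $G_X$ is big, and $G_X^\ast$ is the group given in theorem~\ref{thmA}.
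\end{theorem}

\begin{proof}
Once we know that $G_X$ is big, its type is determined by lemma~\ref{lem:irreducible}. By lemma~\ref{lem:ci} and theorem~\ref{thm:criteria}(1), it is big as soon as $v\ge2$.

We have $C_2=2$, $C_3=5$, $C_4=14$ and $C_{g+1}<4C_g$. So lemma~\ref{lem:ci} gives $v\ge2$ if $g\ge4$, and also if $(g,d)=(3,1)$. In the remaining cases $X$ is a divisor and $g\in\{2,3\}$. Then $N=X^g=m\cdot g!$ for an integer $m\ge1$, and $v=m\cdot g!-C_g$ is at least two unless $m=1$.

So let $m=1$. Then $X$ is a theta divisor, hence symmetric up to translation. If $g=2$, then $G_X^\ast$ is an irreducible connected semisimple subgroup of $\SL_2$, so it equals $\SL_2=\Sp_2$. If $g=3$, then $G_X^\ast$ is an irreducible connected semisimple subgroup of $\SO_6$. The irreducible semisimple subalgebras of $\mathfrak{sl}_6$ that are not big are
\[
 \mathfrak{sl}_2,\qquad\mathfrak{sl}_2\times\mathfrak{so}_3,\qquad\mathfrak{sl}_3,\qquad\mathfrak{sl}_2\times\mathfrak{sl}_3,
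\]
acting by symmetric powers or tensor products of their standard representations. The first two representations are symplectic and the last two are not self-dual. Hence $G_X^\ast=\SO_6$.
\end{proof}

\subsection{Equidistribution}\label{sec:equidistribution}

We finally deduce the Sato--Tate law stated in the introduction. Let $X\subset A$ be a nondivisible smooth complete intersection defined over $\bbF_q$, and fix an isomorphism $F\simeq\bbC$. The Tate twist $\delta_X(d/2)$ is geometrically simple and pure of weight zero. Its trace function on $A(\bbF_{q^n})$ is $(-1)^dq^{-nd/2}$ times the characteristic function of $X(\bbF_{q^n})$. By~\cite[ch.~3]{FFK} it has an arithmetic Tannaka group, a reductive subgroup of $\GL_N(\bbC)$ that contains $G_X$ as a normal subgroup. Let $\Gamma'$ be a maximal compact subgroup of the arithmetic group. The equidistribution theorem~\cite[th.~2 and ch.~4]{FFK} says that
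\[
 \lim_{m\to\infty}\;\frac1m\sum_{n=1}^m\;\frac1{|A(\bbF_{q^n})|}\sum_\psi h\bigl((-1)^dS(\psi)\bigr)\;=\;\int_{\Gamma'}h(\tr\gamma)\,d\gamma
\]
for every bounded continuous function $h\colon\bbC\to\bbC$.

The arithmetic group lies between $G_X^\ast$ and its normalizer. So by theorem~\ref{thm:ci} we may assume after conjugation that, in the three cases of theorem~\ref{thmA} respectively,
\begin{align*}
 \SU(N)\;&\subset\;\Gamma'\;\subset\;\mathrm{U}(N),\\
 \SO(N)\;&\subset\;\Gamma'\;\subset\;\mathrm{U}(1)\cdot\mathrm{O}(N),\\
 \USp(N)\;&\subset\;\Gamma'\;\subset\;\mathrm{U}(1)\cdot\USp(N).
\end{align*}
The distribution of $|\tr\gamma|$ only depends on the image of $\Gamma'$ in $\mathrm{U}(N)/\mathrm{U}(1)$. This image is that of $\SU(N)$ in the first case, that of $\SO(N)$ or $\mathrm{O}(N)$ in the second, and that of $\USp(N)$ in the third. Taking $h(z)=f(|z|)$ concludes the proof. \qed

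\end{document}
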